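\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathit{top}}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Integrable models of area-preserving diffeomorphisms of the sphere with zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
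\maketitle

\begin{abstract}
Katok asked whether a low-dimensional conservative system with zero topological entropy must be a limit of integrable systems.
Bramham answered this in the uniform topology for irrational pseudo-rotations of the disc.
We show that every smooth area-preserving diffeomorphism of the sphere with zero entropy is a uniform limit of integrable diffeomorphisms, and also of Morse--Smale diffeomorphisms, and that either property characterises zero entropy.
Each integrable approximant preserves a smooth area form, though not in general the original one.
\end{abstract}

\section{Introduction}

Nielsen--Thurston theory replaces a surface diffeomorphism, given together with finitely many periodic orbits, by a model which has a finite description and the least entropy in its isotopy class \cite{FLP79}.
Collins \cite{Col03} obtained a version for homoclinic and heteroclinic orbits: the Nielsen entropy of a well-formed trellis is approached by the entropies of uniformly hyperbolic models, although it need not be attained.
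In both theories the model shares a finite amount of data with the given map, and is otherwise unrelated to it.
One would like the model to be uniformly close to the map as well.
Structurally stable diffeomorphisms are uniformly dense \cite{SS75}, but this gives no control of the entropy.

The problem is sharpest when the entropy is zero, since an arbitrarily small perturbation may create horseshoes.
Katok \cite{Kat04} asked whether, in low dimensions, every conservative system with zero topological entropy is a limit of integrable systems.
The ergodic examples of Anosov and Katok \cite{AK70} are such limits by construction.
Bramham \cite{Bra15} proved that every smooth irrational pseudo-rotation of the disc is a uniform limit of periodic diffeomorphisms, and Le Calvez \cite{LeC16} found a finite-dimensional approach to this theorem.
A pseudo-rotation has only one periodic point.
We know of no such result for general maps of zero entropy, which may combine twisting, separatrices, wild invariant continua and infinitely nested islands \cite{FH12,LCT22}.
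Brandenbursky and Khanevsky \cite{BK23} showed that the answer is negative if only autonomous Hamiltonian flows are admitted as models.

In this paper we answer Katok's question for the sphere, in the uniform topology.
We prove that a $C^\infty$ area-preserving diffeomorphism has zero entropy if and only if it is a uniform limit of integrable diffeomorphisms, and if and only if it is a uniform limit of Morse--Smale diffeomorphisms.
No assumption is made on its periodic points or rotation numbers.

The proof has two halves.
In the first, we perturb the map so that it has a nearly dense finite invariant set whose Nielsen entropy is still zero.
The structure theory of Franks and Handel \cite{FH12} reduces this to closing orbits in two kinds of invariant annulus.
One kind is handled by a first-return argument.
For the other we use Bramham's idea of reading periodic pseudo-orbits off pseudoholomorphic cylinders.
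The boundaries of our annuli may be wild, so we construct the cylinders by a different method, from the uniformisation theorem and Schauder's fixed point theorem.
In the second half, we show that a mapping class of zero entropy has an integrable representative which creates no unnecessary intersections with a given triangulation.
For a fine triangulation, this representative is close to the original map.

The sense of the approximation matters.
Each integrable approximant preserves a smooth area form, but the form depends on the approximant, as it does in Bramham's theorem.
We do not show that the original form can be kept, and we do not treat smoother topologies or other surfaces.

\section{Skeletons, annuli and rotation numbers}

We first define the two classes of object which will be compared, namely integrable maps and finite invariant sets of zero Nielsen entropy.
We then recall the results of Franks and Handel, and use them to find a system of invariant annuli adapted to a given collection of balls.

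\subsection{Integrable maps and skeletons}

Let $S$ be the round sphere, with area form $\omega$, and let $d$ be the uniform distance between maps.
All homeomorphisms preserve orientation.
A \emph{conservative} diffeomorphism is a $C^\infty$ diffeomorphism of $S$ preserving $\omega$.
For such a map, every component of an invariant open set is periodic, every invariant open disc contains a fixed point (Brouwer), every invariant non-separating continuum contains a fixed point (Cartwright--Littlewood), and there are at least two fixed points in all.

\begin{definition}[Integrable diffeomorphism]
A $C^\infty$ diffeomorphism of $S$ is \emph{integrable} if it preserves a smooth area form and a non-constant Morse--Bott function.
\end{definition}

The level sets of the function are finite graphs, so an integrable diffeomorphism has zero entropy.

\begin{definition}[Skeleton]
A finite invariant set $X$ of a homeomorphism $f$, with at least three points, is a \emph{skeleton} if the mapping class of $f$ relative to $X$ has no pseudo-Anosov component.
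\end{definition}

If $f$ is a diffeomorphism of zero entropy, then every finite invariant set with at least three points is a skeleton \cite{FLP79}.

An \emph{annulus} is always an open annulus in $S$, unless we say otherwise.
A \emph{crossing arc} is a properly embedded arc joining its two ends.
A homeomorphism of an annulus which exchanges the ends has a fixed point, as one sees by adding the ends to form a sphere.

\begin{definition}[Rotational set]
Let $G$ be a homeomorphism of an annulus $A$ preserving each end.
A finite invariant set $Y\subset A$ is \emph{rotational} if the mapping class of $G$ relative to $Y$ and the two ends has finite order.
\end{definition}

This is the case if $Y$ lies on finitely many disjoint crossing arcs which $G$ permutes up to homotopy relative to $Y$, since the arcs cut $A$ into discs.

\subsection{Rotation numbers}

Let $a$ and $b$ be distinct fixed points of a conservative diffeomorphism $F$.
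Blowing them up gives a diffeomorphism of a closed annulus.
We write $\rho_{a,b}(x)$ for the rotation number of $x$ in this annulus.
The function $\rho_{a,b}$ is defined up to sign and the addition of an integer, so the distance $\|\rho_{a,b}\|$ to the nearest integer is well defined.

The following results are from \cite{FH12}.
Part (1) is also a case of \cite[Theorem A]{LCT22}, and part (2) is contained in \cite[Theorem 1.2]{FH12}.

\begin{theorem}[Franks--Handel]\label{thm:FH}
Let $F$ be conservative, with $\htop(F)=0$.
\begin{enumerate}
\item For any two fixed points $a,b$, the function $\rho_{a,b}$ is defined and continuous at every point of the closed annulus.
\item If $F$ has infinite order and at least three periodic points, then the maximal invariant annuli in $S\setminus\Fix(F)$ are pairwise disjoint, and contain every recurrent point which is not fixed.
\end{enumerate}
\end{theorem}

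\begin{lemma}\label{lem:rotation}
Let $F$ be conservative, with $\htop(F)=0$.
\begin{enumerate}
\item Let $E\subset S\setminus\{a,b\}$ be connected, either open or compact, and invariant under $F^n$. If $E$ does not separate $a$ from $b$, then $\rho_{a,b}$ is constant on $E$, with value in $\frac1n\Z$.
\item Let $A$ be an invariant annulus without fixed points. Then $A$ separates some pair of fixed points. The restriction of $\|\rho_{a,b}\|$ to $A$ is the same for all pairs $a,b$ separated by $A$, and does not vanish identically on any non-empty open subset.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $E$ lifts homeomorphically to the universal cover of $S\setminus\{a,b\}$, and the lift of $F^n$ translates the lifted set by an integer $j$.
A point which returns infinitely often to a compact subset of $E$ has rotation number $j/n$.
Such points are dense in $E$, and $\rho_{a,b}$ is continuous.

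(2) The ends of $A$ are preserved, so each component of $S\setminus A$ contains a fixed point.
If $A$ separates $a$ from $b$, then the rotation number of a recurrent point can be computed in the universal cover of $A$, without reference to $a$ and $b$.
The first claim follows by continuity.
If $\rho_{a,b}$ were an integer on an open subset of $A$, then by Atkinson's theorem \cite{Atk76} some lift of $F|_A$ would have a recurrent point.
By Brouwer's theorem it would have a fixed point.
\end{proof}

For $x\notin\Fix(F)$, define
\[
\varrho_F(x)=\sup\{\|\rho_{a,b}(x)\| : a,b\in\Fix(F),\ a\neq b\}.
\]
This function is invariant under any diffeomorphism commuting with $F$.
On an invariant annulus without fixed points, Lemma~\ref{lem:rotation} shows that each $\|\rho_{a,b}\|$ equals $\varrho_F$ if the annulus separates $a$ from $b$, and vanishes if it does not.

\subsection{Systems of annuli}

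If a connected open set $E\subset S\setminus\{a,b\}$ separates $a$ from $b$, we call a component of $S\setminus E$ containing neither point a \emph{hole}.
The union $\widehat E$ of $E$ and its holes is an annulus.

\begin{lemma}\label{lem:fill}
Let $F$ be conservative, with $\htop(F)=0$, and let $E$ be a component of an invariant open subset of $S\setminus\{a,b\}$.
Suppose that $\rho_{a,b}$ takes an irrational value on $\overline E\setminus\{a,b\}$, and takes only irrational values on $\partial E\setminus\{a,b\}$.
Then $E$ is invariant and separates $a$ from $b$, and $\widehat E\setminus E$ is nowhere dense and contains no periodic point.
\end{lemma}

\begin{proof}
The set $E$ is periodic, so it separates $a$ from $b$ by Lemma~\ref{lem:rotation}(1).
Its iterates are linearly ordered between $a$ and $b$, and $F$ preserves the order, so $E$ is invariant.
A hole containing an interior point or a periodic point would be periodic.
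Then $\rho_{a,b}$ would be rational on this hole, by Lemma~\ref{lem:rotation}(1), although its boundary lies in $\partial E$.
\end{proof}

In particular, disjoint sets $E$ of this kind have disjoint annuli $\widehat E$.

\begin{proposition}\label{prop:system}
Let $f$ be conservative, of infinite order, with $\htop(f)=0$, and let $U_1,\ldots,U_m$ be open balls.
There are a finite invariant set $X_0$ and a finite family $\mathcal A$ of disjoint annuli in $S\setminus X_0$, permuted by $f$ and with ends preserved by their return maps, such that each $U_i$ satisfies one of the following.
\begin{enumerate}
\item[(a)] It meets $X_0$.
\item[(b)] It contains a crossing arc of an annulus of $\mathcal A$, whose orbit is used for no other ball.
\item[(c)] It is contained in an annulus of $\mathcal A$ without periodic points.
\end{enumerate}
\end{proposition}

\begin{proof}
If $f$ has only two periodic points, take these as $X_0$ and their complement as the only annulus.
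So suppose that there are at least three.
In each ball containing a periodic point choose one, and let $X_0$ be the union of their orbits.

Let $\Omega$ be the set of points having a neighbourhood without periodic points on which $\rho_{a,b}$ is constant, for every iterate of $f$ and every pair of its fixed points.
This set is open and invariant.
Let $W$ be a component of $\Omega$, with return map $F$, and let $x\in W$ be recurrent.
By Theorem~\ref{thm:FH}(2) and Lemma~\ref{lem:rotation}(2), there are fixed points $a,b$ of $F$ for which the constant value $r$ of $\rho_{a,b}$ on $W$ is not an integer.

We claim that $r$ is irrational.
Suppose that $r=p/q$, and let $A'$ be the maximal annulus for $F^q$ which contains $x$.
For $F^q$, the function $\rho_{a,b}$ is an integer near $x$, so $A'$ does not separate $a$ from $b$.
Let $D$ be the open disc formed by $A'$ and the component of its complement which avoids $a$ and $b$, and let $a'$ be a fixed point of $F^q$ in this component.
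We have $F(A')\neq A'$, since otherwise $D$ would be $F$-invariant and $r$ would be an integer.
So $F(A')$ is disjoint from $A'$, and the discs $D$ and $F(D)$, which have equal areas, are disjoint.
Now take rotation numbers for $F^q$.
Since $A'$ separates $a'$ from $b$, the constant value of $\rho_{a',b}$ on $W$ is not an integer.
Conjugating by $F$, the same holds for $\rho_{F(a'),b}$.
But $\rho_{F(a'),b}$ is an integer on $D$, which contains $x$.
This contradiction proves the claim.

By Lemma~\ref{lem:fill}, $\widehat W$ is an annulus without periodic points.
The annuli $\widehat W$ are disjoint and are permuted by $f$.
We put in $\mathcal A$ the orbits of those which contain a ball $U_i\subset\Omega$.

On each remaining ball $U_i$, some function $\rho_{a_i,b_i}$ is not constant.
Let $F$ now be an iterate of $f$ which fixes $X_0$ pointwise, fixes all the $a_i$ and $b_i$, and preserves the annuli already chosen.
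On each of these annuli $\varrho_F$ is constant.
For each remaining ball, write $\rho=\rho_{a_i,b_i}$, and choose an open interval $J_i$ with irrational endpoints whose closure lies in the interior of $\rho(U_i)$.
We require that $\overline{J_i}$ avoid $\frac12\Z$ and the rotation numbers on the two boundary circles.
We also require that the sets $\|\overline{J_i}\|$ be disjoint from each other and from the constants just mentioned.

Choose $x_-,x_+\in U_i$ with $\rho(x_-)<\inf J_i$ and $\rho(x_+)>\sup J_i$.
For $r\in J_i$, the set $\{\rho=r\}$ is compact and separates $x_-$ from $x_+$ in $S$.
One of its components therefore separates them.
Let $E$ be the component of $\rho^{-1}(J_i)$ containing this continuum.
By Lemma~\ref{lem:fill}, $\widehat E$ is an $F$-invariant annulus on which $\rho$ takes values in $\overline{J_i}$.
So it contains no fixed point of $F$, and $\varrho_F=\|\rho\|$ on it.
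The holes of $E$ have no interior, so $x_-$ and $x_+$ lie in different components of $S\setminus\widehat E$.
Hence $U_i$ contains a crossing arc of $\widehat E$.

Suppose that $f^j(E)$ meets $E$.
Then $\rho$ is not an integer on $f^j(\widehat E)$, so $\|\rho\|=\varrho_F$ there.
Since $\varrho_F$ is $f$-invariant, $\rho$ maps $f^j(E)$ into $\pm J_i+\Z$, and by connectedness into $J_i$.
Thus $f^j(E)\subset E$, and equality holds by symmetry.
So the iterates of $\widehat E$ are disjoint or equal, and we add them to $\mathcal A$.
The values of $\varrho_F$ show that the different orbits of annuli are disjoint.
No annulus of $\mathcal A$ contains a fixed point of $F$.
Hence none meets $X_0$, and none has its ends exchanged by its return map.
\end{proof}

\section{Crossing arcs and time functions}

In this section we create rotational sets by small perturbations, in the annuli of cases (b) and (c) of Proposition~\ref{prop:system}.
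Throughout, $G$ is a conservative diffeomorphism, and $A$ is an invariant annulus whose ends are preserved.

\subsection{Annuli with a short crossing arc}

\begin{lemma}\label{lem:firstreturn}
Let $B\subset A$ be a connected open set containing a crossing arc.
There is a diffeomorphism $\xi$, compactly supported in $B$, such that $G\xi$ has a rotational periodic orbit meeting $B$.
\end{lemma}

\begin{proof}
Let $n\geq1$ be least with $G^n(B)\cap B\neq\emptyset$.
Choose $x\in B$ with $y=G^n(x)\in B$, and choose $\xi$ with $\xi(y)=x$.
The point $y$ has period $n$ under $G\xi$.
Let $c_0\subset B$ be a crossing arc through $y$, and put $c_i=G^i\xi(c_0)$ for $1\leq i\leq n$.
Then $G\xi$ maps $c_i$ to $c_{i+1}$ for $i<n$.
The arcs $c_0,\ldots,c_{n-1}$ are disjoint, and each contains one point of the orbit.
The arc $c_n$ passes through $y$ and avoids $c_1,\ldots,c_{n-1}$.
If $n\geq2$, it lies with $c_0$ in a disc containing no other point of the orbit, so the two are homotopic.
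If $n=1$, the orbit is trivially rotational.
\end{proof}

\subsection{Time functions}\label{sec:time}

Assume in this subsection that neither component of $S\setminus A$ is a point.
The prime-end compactification of $A$ is a closed annulus, to which $G$ extends.
Its universal cover is a closed strip, with interior $\widetilde A$, horizontal coordinate $\pi$ and deck transformation $T$.
Fix a lift $\widetilde G$, and integers $p$ and $q\geq4$ such that $p/q$ lies outside its rotation interval.
Put
\[
K=\widetilde G^{\,q}\,T^{-p}.
\]
The orbits of $K$ drift at a uniformly non-zero rate.
So $K$ acts freely and properly on the closed strip, and the quotient is a closed annulus $\overline Q$ with interior $Q=\widetilde A/K$.
If $\bar\rho$ is the mean rotation number, then $Q$ has area
\[
\delta=|q\bar\rho-p|\,\area(A).
\]

Choose a smooth family of Riemannian metrics $m_\tau$ on $S$, for $\tau\in\R$, all with area form $\omega$, such that $m_0$ is the round metric and $m_{\tau+1}=G^*m_\tau$.
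We can arrange that for $|\tau|\leq2$ the norms of $m_\tau$ and $m_0$ agree up to a factor $L$ which depends only on a bound for $\|DG\|$.
We lift these metrics to $\widetilde A$.

\begin{definition}[Time function]
A \emph{time function} is a continuous real function $t$ on the closed strip, with $t\circ K=t-q$, which has the following property.
For some function $s$ and some finite $M$, the map $(s,t)$ is a conformal diffeomorphism onto $(0,M)\times\R$, when $\widetilde A$ is given the metric $m_{t(x)}$ at each point $x$.
\end{definition}

This metric is $K$-invariant, and $s\circ K=s$.
The inverse $u$ of $(s,t)$ satisfies $u(s,t+q)=K^{-1}u(s,t)$.
It is a pseudoholomorphic cylinder in the mapping torus, of the kind used in \cite{Bra15}.
Conformality gives the energy identity
\begin{equation}\label{eq:energy}
\int_0^M\!\!\int_0^q|\partial_su|^2_{m_t}\,dt\,ds=\int_0^M\!\!\int_0^q|\partial_tu|^2_{m_t}\,dt\,ds=\delta.
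\end{equation}
If $t$ is a time function, then so is each of its \emph{shifts}
\[
t\circ(\widetilde G^{\,j}T^k)^{-1}-j,\qquad j,k\in\Z.
\]
The shift with $(j,k)=(q,-p)$ is $t$ itself.

\begin{lemma}[Existence of time functions]\label{lem:existence}
For each $x_0\in\widetilde A$ there is a time function with $t(x_0)=0$.
\end{lemma}

\begin{proof}
Fix a continuous function $\beta$ on the closed strip with $\beta\circ K=\beta-q$ and $\beta(x_0)=0$.
For $R>0$, let $\chi_R$ be the nearest-point map from $\R$ to $[-R,R]$.
Given $v\in C(\overline Q)$, the metric $m_{\beta+\chi_R(v)}$ descends to $Q$.
Uniformise $Q$ as $(0,M)\times\R/q\Z$ for this metric, and lift the second coordinate to a function $t$ with $t\circ K=t-q$ and $t(x_0)=0$.

The conformal structures which occur have dilatation bounded in terms of $R$, relative to the one with $v=0$.
So the uniformising maps extend to $\overline Q$, form a precompact family, and depend continuously on $v$ \cite{LV73}.
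By Schauder's theorem, the map $v\mapsto t-\beta$ of $C(\overline Q)$ has a fixed point.
We show that $|t-\beta|<R$ at this fixed point when $R$ is large.
The identity \eqref{eq:energy} holds for the truncated metric, since its area form is $\omega$.

Neither end of $A$ is a point, so a short path in $A$ has small diameter in the prime-end compactification \cite[Chapter 2]{Pom92}.
As $K$ has no fixed points and commutes with $T$, there is $c>0$ with the following property.
A path in $\widetilde A$ of round length at most $c$ does not join a point to its $K$-preimage, and $\pi$ varies by less than $1$ along it.

Given $R'$, choose $R$ so large that $|\tau-\beta|<R$ on $\{|\pi|\leq R'\}$ for all $\tau\in[0,q]$.
Let $\Sigma=\{0\leq t\leq q\}$.
On $\Sigma\cap\{|\pi|\leq R'\}$ the truncation has no effect, and the metric is comparable to the round one.
The constants in this comparison, and the constants $C_i$ below, do not depend on $R'$.

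Let $I$ be the set of $s$ for which the path $u(s,[0,q])$ meets $\{|\pi|\leq R'-1\}$.
Such a path either stays in $\{|\pi|\leq R'\}$ and joins a point to its $K$-preimage, or has a subpath in this region along which $\pi$ varies by $1$.
In both cases it has length at least $c$ in the region.
By \eqref{eq:energy} and the Cauchy--Schwarz inequality, $I$ has measure at most $C_1$.
Applying \eqref{eq:energy} again, there is $\tau\in[0,q]$ for which the part of the arc $\{t=\tau\}$ in $\{|\pi|\leq R'-1\}$ has length at most $C_2$.

This arc meets any fixed path from $x_0$ to $K^{-1}(x_0)$.
For large $R'$, it therefore lies entirely in $\{|\pi|\leq C_3\}$.
The strip $\Sigma$ lies between the images of the arc under $K$ and $K^{-1}$, so it lies in $\{|\pi|\leq C_4\}$.
If $R'>C_4$, then $|t-\beta|<R$ on $\Sigma$, and hence everywhere.

Finally, $(s,t)$ is quasiconformal, so $t$ is locally H\"older.
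The Beltrami coefficient of $m_{t(x)}$ is then locally H\"older, and the usual bootstrap shows that $(s,t)$ is a smooth diffeomorphism.
\end{proof}

The next lemma takes the place of positivity of intersections.
Its proof is the standard uniqueness argument for quasilinear equations in divergence form \cite[Theorem 10.7]{GT01}.

\begin{lemma}[Ordering of time functions]\label{lem:order}
Two time functions are either equal, or unequal at every point of $\widetilde A$.
\end{lemma}

\begin{proof}
Let $t,t'$ be time functions.
Their difference $v=t-t'$ descends to $\overline Q$, so it is bounded.
Write $\langle\ ,\ \rangle$ and $\langle\ ,\ \rangle'$ for the inner products on $1$-forms given by the two metrics on $Q$.
These are uniformly equivalent, and
\[
|\langle\alpha_1,\alpha_2\rangle-\langle\alpha_1,\alpha_2\rangle'|\leq C\,|v|\,|\alpha_1|\,|\alpha_2|.
\]
Let $\phi$ be a locally Lipschitz function on $Q$ with finite Dirichlet integral.
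In the coordinates $(s,t)$ we have $\int_Q\langle d\phi,dt\rangle\,\omega=\iint\partial_t\phi\,ds\,dt=0$.
The same holds for $t'$, and subtraction gives
\[
\Big|\int_Q\langle d\phi,dv\rangle\,\omega\Big|\leq C\int_Q|v|\,|d\phi|\,|dt'|\,\omega .
\]
Take $\phi=1/\eta-1/\max(v,\eta)$ with $\eta>0$.
By the Cauchy--Schwarz inequality,
\[
\int_Q|d\log\max(v,\eta)|^2\,\omega\leq C^2\int_Q|dt'|^2\,\omega .
\]
The right side is finite and independent of $\eta$.
If $v$ took both signs, letting $\eta\to0$ would contradict the Poincar\'e inequality on a compact connected subsurface containing points of both signs in its interior.
So we may assume that $v\geq0$.
Locally $v$ solves a linear elliptic equation $\operatorname{div}(\mathbf{a}\nabla v+\mathbf{b}v)=0$ with smooth coefficients.
By Harnack's inequality, either $v>0$ everywhere or $v\equiv0$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $U_1,\ldots,U_r\subset A$ be open balls.
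Suppose that $\delta$ is sufficiently small, in terms of $L$ and the radii of the balls only.
Then there is a diffeomorphism $\xi$, compactly supported in $A$, with $d(\xi,\id)\leq 2L\sqrt{r\delta}$, such that $G\xi$ has a rotational set meeting every $U_i$.
\end{lemma}

\begin{proof}
Lift $U_i$ to $\widetilde A$, let $x_0$ be its centre, and take a time function with $t(x_0)=0$.
Put $s_0=s(x_0)$.
We first show that the unit disc about $(s_0,0)$ lies in $(0,M)\times\R$, and that $u$ maps it into $U_i$.

Since $q\geq4$, the identity \eqref{eq:energy} and the length--area inequality give a radius $\ell\in(1,2)$ with the following property.
The part of the circle of radius $\ell$ about $(s_0,0)$ which lies in $(0,M)\times\R$ has image of round length $O(L\sqrt\delta)$.
Let $\Delta$ be the part of the corresponding disc in $(0,M)\times\R$.
The set $u(\Delta)$ contains $x_0$ and has area at most $\delta$.
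So its boundary in $\widetilde A$ meets the ball with centre $x_0$ and half the radius of $U_i$.
A boundary component meeting this ball is too short to approach $\partial U_i$.
It cannot be a properly embedded arc, so it is the image of the whole circle.
Hence $\Delta$ is a full disc, and $u(\Delta)\subset U_i$.

By \eqref{eq:energy}, we can choose $s_*$ with $|s_*-s_0|<1$ and
\begin{equation}\label{eq:loop}
\int_0^q|\partial_tu(s_*,t)|^2_{m_t}\,dt\leq\delta .
\end{equation}
For $0\leq\tau\leq1$, consider the points
\[
\widetilde G^{\,j}T^k\,u(s_*,j+\tau),\qquad j,k\in\Z .
\]
Each lies on the arc $\{t'=\tau\}$ for the corresponding shift $t'$ of $t$, at the value $s_*$ of the conjugate coordinate.
Do this for every ball.
Let $Y_\tau$ be the projection to $A$ of all these points, and $\mathcal L_\tau$ the projection of the family of arcs.
Both are finite.
By Lemma~\ref{lem:order}, two of the lifted arcs are disjoint unless their time functions coincide.
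So $\mathcal L_\tau$ is a continuously moving system of disjoint crossing arcs, and the points of $Y_\tau$ move on them without collision.
Moreover $Y_0$ meets every $U_i$, and
\[
G(Y_1)=Y_0,\qquad G(\mathcal L_1)=\mathcal L_0 .
\]

Since $m_{j+\tau}=(G^j)^*m_\tau$, the estimate \eqref{eq:loop} bounds the integral over $\tau\in[0,1]$ of the sum of the squared round speeds of all points of $Y_\tau$ by $L^2r\delta$.
So the integral of the greatest speed is at most $L\sqrt{r\delta}$.
Extend the velocities to a time-dependent vector field, supported in small discs about the moving points, whose norm is nowhere more than twice the greatest speed.
Let $\xi$ be its time-one map.
It satisfies the stated estimate and carries $Y_0$ to $Y_1$.
It also carries $\mathcal L_0$ to a system homotopic to $\mathcal L_1$ relative to $Y_1$.
Hence $Y_0$ is a rotational set for $G\xi$.
\end{proof}

\subsection{Annuli without periodic points}

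\begin{theorem}[Closing in aperiodic annuli]\label{thm:aperiodic}
Suppose that $A$ contains no periodic point of $G$.
Let $U_1,\ldots,U_r\subset A$ be open balls, and let $\epsilon>0$.
There is a diffeomorphism $\xi$ with $d(\xi,\id)<\epsilon$ such that $G\xi$ has a rotational set in $A$ meeting every $U_i$.
It is the identity on $S\setminus A$, and near each component of $S\setminus A$ which is not a point.
\end{theorem}

\begin{proof}
Compactify $A$ by prime ends, or by the circle of directions at an end which is a point.
The extension of $G$ preserves a measure of full support, so it is chain transitive.
By a theorem of Franks \cite{Fra88}, every rational in the interior of its rotation interval is the rotation number of a periodic orbit.
At most two such numbers arise on the boundary, so the interval is a single number $\alpha$.
If $\alpha$ were rational, the theorems of Atkinson and Brouwer would give a periodic point in $A$, as in Lemma~\ref{lem:rotation}.
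So we can choose $p$ and $q\geq4$ with $|q\alpha-p|$ non-zero and as small as we please.
If neither end is a point, Lemma~\ref{lem:close} completes the proof.

If an end is a point $a$, then $DG(a)$ is conjugate to an irrational rotation.
Having chosen $p$ and $q$, make a $C^1$-small conservative perturbation near $a$ which fixes $a$, and after which $G$ is linear near $a$ in area-preserving coordinates.
Remove from $A$ a small invariant closed disc about $a$, first shrinking the balls so that their closures lie in $A$.
The perturbation is uniformly small on the blown-up annulus, so we can keep the rotation interval within $\frac12|\alpha-p/q|$ of $\alpha$.
The constant $L$ stays bounded, and $\delta\leq2|q\alpha-p|\area(A)$.
Now apply Lemma~\ref{lem:close} to the smaller annulus.
\end{proof}

\section{Integrable Diffeomorphisms}

We now turn the perturbations of the previous section into models.
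The results of the paper are collected in the following statement.

\begin{maintheorem}
Let $f$ be a $C^\infty$ diffeomorphism of the sphere preserving area and orientation.
The following are equivalent.
\begin{enumerate}
\item The topological entropy of $f$ is zero.
\item The map $f$ is a uniform limit of integrable diffeomorphisms.
\item The map $f$ is a uniform limit of Morse--Smale diffeomorphisms.
\end{enumerate}
\end{maintheorem}

The usual canonical form of a mapping class of zero entropy is periodic outside a collection of twist annuli.
The next example shows why this form cannot serve as the model.

\begin{example}\label{ex:eight}
Let $f$ be the time-one map of a Hamiltonian flow with a figure-eight separatrix.
Take a skeleton containing long periodic orbits close to the separatrix on each of its three sides.
The canonical form is the identity on a three-holed sphere lying between these orbits.
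This region runs along the separatrix, where $f$ moves points by a definite amount.
To remain close to $f$, we must replace the identity by a flow along the separatrix.
\end{example}

\subsection{Construction of integrable models}

\begin{theorem}[Integrable models relative to a triangulation]\label{thm:model}
Let $X$ be a skeleton for a homeomorphism $f$, and let $\Gamma$ be a triangulation of $S$ with vertex set $X$.
There is a homeomorphism $g$, isotopic to $f$ relative to $X$ and topologically conjugate to an integrable diffeomorphism, such that
\[
f(e)\cap e'=\emptyset\quad\Longrightarrow\quad g(e)\cap e'=\emptyset
\]
for all closed edges $e,e'$ of $\Gamma$.
\end{theorem}

\begin{proof}
Call $(e,e')$ \emph{separated} if $f(e)\cap e'=\emptyset$.
It is enough to construct an integrable $g$ in the class of $f$, and a triangulation $\Gamma_*$ isotopic to $\Gamma$ relative to $X$, with $g(e_*)\cap e'_*=\emptyset$ for all separated pairs.

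Let $\mathcal C$ be the canonical reduction system \cite{FM12}.
Some iterate of $f$ is isotopic to a product of non-zero powers of the Dehn twists about the curves of $\mathcal C$.
The \emph{sign} of a curve is the sign of its exponent; it is constant along orbits of curves.
Cutting along $\mathcal C$ gives a compact surface $\Pi$, on which $f$ induces a class of finite order.
Represent this class by an isometry $\iota$ of a finite-area hyperbolic metric on $\Pi\setminus X$ with geodesic boundary.

\medskip\noindent\emph{Bands.}
Put $\Gamma$ in minimal position with $\mathcal C$, which then cuts the edges into \emph{strands}.
Each strand is homotopic, with its ends sliding along $\partial\Pi$, to a unique simple geodesic whose ends are perpendicular to $\partial\Pi$ or run into cusps.
Surround these geodesics and their $\iota$-iterates by thin \emph{bands}, permuted by $\iota$ and tapering at the cusps.
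We take them so thin that two bands meet outside $X$ only if their geodesics cross.
Each band is ruled by parallel copies of its geodesic.
Once the band is co-oriented, these are labelled by a \emph{height} in $[-1,1]$, which is preserved by $\iota$.

We shall assign a height $y(\sigma)$ to each strand, and a \emph{drift} $\mu$ to each orbit of bands, so that the following hold.
\begin{enumerate}
\item[(i)] Strands in the same band have heights in the order given by $\Gamma$.
\item[(ii)] Let $(e,e')$ be separated, let $\sigma$ be a strand of $e$ in a band $B$, and let $\sigma'$ be a strand of $e'$ in $\iota B$. Then $y(\sigma)+\mu$ and $y(\sigma')$ are strictly ordered in the same way as the corresponding passages of $f(e)$ and $e'$ through $\iota B$.
\item[(iii)] If $\mu\neq0$, then every band of the orbit contains a strand and joins curves of opposite signs, and the drift is in the direction of the twist at both ends.
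\end{enumerate}

\noindent\emph{Heights.}
Fix a co-oriented band $B$.
If an end of $B$ is a cusp, then (ii) is vacuous, since $f(e)$ and $e'$ would share a vertex.
In this case we take $\mu=0$.

Otherwise, lift $B$ to the universal cover of $S\setminus X$.
It joins two lifted curves of $\mathcal C$.
These cut off open intervals $I_0,I_1$ of the circle at infinity, both ordered by the co-orientation.
A lifted edge passing through the lifted band has one endpoint in each interval.
If two distinct such lifts do not cross, then one is below the other at both ends, with equality at one end at most, and only if they share a vertex.
This is the order meant in (i) and (ii).

Let $n\geq1$ be least such that $\iota^n$ preserves $B$ with its co-orientation, and let $\Phi$ be the lift of $f^n$ preserving the lifted band.
A power of $\Phi$ is that lift of a multitwist which is the identity on the lifted component of $\Pi$.
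So $\Phi$ has no fixed point in $I_0$ or $I_1$, and moves each interval clockwise or anticlockwise according to the sign of its curve.
It moves both intervals up, or both down, exactly when the two signs are opposite.

For $j\in\Z$ and a strand $\sigma$ in $\iota^jB$, pull back the edge containing $\sigma$ by $f^j$.
This gives a geodesic $\gamma(j,\sigma)$ from $I_0$ to $I_1$, and $\gamma(j,\sigma)=\Phi\gamma(j+n,\sigma)$.
We look for numbers $Y(j,\sigma)$ and $D$ with
\[
Y(j,\sigma)=Y(j+n,\sigma)+D,
\]
such that $Y(j,\sigma)<Y(j',\sigma')$ whenever $\gamma(j,\sigma)$ is below $\gamma(j',\sigma')$ and the two are compared by (i) or (ii).
Then $y(\sigma)=Y(j,\sigma)+jD/n$ and $\mu=D/n$ satisfy (i) and (ii).

The required inequalities form a finite directed graph on the pairs $(j\bmod n,\sigma)$.
If this graph has no cycle, we can solve them with $D=0$.
A cycle gives a chain of inequalities from $(j,\sigma)$ to $(j+kn,\sigma)$, along which neither endpoint decreases and at least one increases.
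So $k\neq0$, and $\Phi$ moves the two intervals in the same direction.
Since $j$ changes by at most one at each step, every band $\iota^jB$ contains a strand.
In this case, let $Y(j,\sigma)$ be the endpoint of $\gamma(j,\sigma)$ in $I_0$, in an increasing coordinate in which $\Phi$ is translation by $D=\pm1$.
The inequalities (ii) hold strictly, and ties in (i) are removed by a small perturbation depending only on $(j\bmod n,\sigma)$.
Condition (iii) also holds.

If an iterate of $\iota$ reverses the co-orientation of $B$, then it exchanges the ends of $B$, so the signs are equal and $\mu=0$.
Averaging our solution with the negative of the one for the opposite co-orientation, we can ensure that reversing the co-orientation changes the signs of the heights.
Finally, we scale all heights and drifts to be less than $\frac14$ in absolute value.

\medskip\noindent\emph{The flow.}
Call a band \emph{drifting} if $\mu\neq0$.
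A drifting band meets no other band.
Indeed, some iterate of the other band contains a strand, the same iterate of the drifting band contains one by (iii), and strands are disjoint.

Choose an $\iota$-invariant smooth area form $\omega_0$ on $\Pi$, and an $\iota$-invariant Morse function $H$ as follows.
It is critical at the points of $X$.
It equals $1$ on the positive boundary circles and increases towards them, and equals $-1$ on the negative ones and decreases towards them, with no critical points on $\partial\Pi$.
On each drifting band, it has non-zero derivative along the band and is constant across it.
This is possible because the drifting bands are disjoint and join circles of opposite signs.
Fix the sign convention for the Hamiltonian vector field $V_H$ so that it runs along each boundary circle in the direction of the twist.
By (iii), it then crosses each drifting band in the direction of the drift.

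Choose a smooth $\iota$-invariant function $\lambda>0$ such that, on the part of each drifting band with heights in $[-\frac12,\frac12]$, the field $\lambda V_H$ changes the height at the constant rate $\mu$.
Outside the drifting bands we take $\lambda$ very small.
Let $\psi$ be the time-one map of $\lambda V_H$, and put $g=\iota\psi$ on $\Pi$.
This map preserves $H$ and the area form $\omega_0/\lambda$.

\medskip\noindent\emph{The cylinders.}
Near each circle of $\partial\Pi$, take action--angle coordinates $(r,\theta)$ for the flow, with $\theta\in\R/\Z$.
In these coordinates $g$ acts on each level circle by a rigid motion.
Recover $S$ by inserting a cylinder $[0,1]\times\R/\Z$ for each curve of $\mathcal C$, attached by the angle coordinates.
Extend $g$ affinely over the cylinders, choosing the numbers of full twists so that $g$ is isotopic to $f$ relative to $X$.

Define $\Gamma_*$ by placing each strand at its height, and joining the strands by straight segments in the cylinders, in the homotopy classes given by $\Gamma$.
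The image $g(\Gamma_*)$ is also straight in the cylinders.
In $\Pi$, the image of a strand lies at height $y+\mu$ in the next band, or as close to this as we please.

Let $(e,e')$ be separated.
Two bands whose geodesics cross cannot contain strands of $g(e_*)$ and $e'_*$ respectively, since $f(e)$ and $e'$ would then intersect essentially.
In a common band the heights differ, by (ii).
So $g(e_*)$ and $e'_*$ do not meet in $\Pi$.

In a cylinder, two straight segments meet only if some lifts have their ends in opposite orders on the two boundary lines.
But on each line, the ends appear in the order in which the disjoint lifts of $f(e)$ and $e'$ cross the lifted curve.
If the two lifts continue along the same lifted band, this is (ii).
If they do not, it holds because distinct geodesics perpendicular to a line are disjoint.
So $g(e_*)\cap e'_*=\emptyset$.
The same argument, using (i), shows that $\Gamma_*$ is embedded, and it is isotopic to $\Gamma$ by construction.

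On each cylinder and its adjoining collars, $g$ has the form $(r,\theta)\mapsto(r,\theta+\kappa(r))$ with $\kappa$ piecewise smooth, up to a reflection of both coordinates.
Smoothing $\kappa$ slightly does not affect the disjointness.
The area form extends over the cylinders as $dr\wedge d\theta$, and $H$ extends as an invariant function of $r$ with one non-degenerate extremum in each cylinder.
Thus $g$ is integrable.
\end{proof}

\begin{corollary}\label{cor:model}
For every homeomorphism $f$ and every $\epsilon>0$ there is $\eta>0$ with the following property.
If some homeomorphism $f'$ with $d(f,f')<\eta$ has an $\eta$-dense skeleton, then there is an integrable diffeomorphism within $\epsilon$ of $f$.
\end{corollary}

\begin{proof}
Let $X$ be the skeleton, and $\Gamma$ a Delaunay triangulation with vertex set $X$.
Its triangles have diameter at most $2\eta$.
Apply Theorem~\ref{thm:model} to $f'$, obtaining $g$.
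We may assume that $\epsilon$ is small.
If $\eta$ is small enough, then for each triangle $\Delta$ the sets $f(\Delta)$ and $f'(\Delta)$ lie in a ball $B$ of radius $\epsilon/8$.
The curve $g(\partial\Delta)$ passes through a vertex in $B$, and avoids every edge which is disjoint from $B$.
So it lies in the concentric ball $B'$ of radius $\epsilon/4$.
The disc $g(\Delta)$ has no point of $X$ in its interior, whereas $S\setminus B'$ contains such points.
Hence $g(\Delta)\subset B'$, and $d(f,g)\leq\epsilon/2$.

We have $g=hg_0h^{-1}$, with $g_0$ integrable and $h$ a homeomorphism.
Replacing $h$ by a sufficiently close diffeomorphism gives the result.
\end{proof}

\subsection{Existence of dense skeletons}

\begin{theorem}[Closing without creating entropy in the mapping class]\label{thm:skeleton}
Let $f$ be conservative, with $\htop(f)=0$, and let $\eta>0$.
There is a diffeomorphism $f'$ with $d(f,f')<\eta$ which has an $\eta$-dense skeleton.
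\end{theorem}

\begin{proof}
If $f$ has finite order, take $f'=f$.
Otherwise, cover $S$ by finitely many balls, each of diameter less than $\eta$ and with image under $f$ of diameter less than $\eta$.
Let $X_0$ and $\mathcal A$ be given by Proposition~\ref{prop:system}.

For each ball $U_i$ of type (b), apply Lemma~\ref{lem:firstreturn} to the return map of its annulus $A$, taking $B$ to be the component of $U_i\cap A$ which contains the crossing arc.
For each orbit of annuli of type (c), choose one annulus $A$ in the orbit.
Each ball contained in this orbit has an iterate in $A$, and we choose a smaller ball inside that iterate.
Apply Theorem~\ref{thm:aperiodic} to the return map of $A$ and these smaller balls.

We obtain perturbations in disjoint annuli, at most one in each orbit of annuli.
Let $\xi$ be their product, and put $f'=f\xi$.
If the perturbations of type (c) are small enough, then $d(f,f')<\eta$.
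Let $X$ be the union of $X_0$ and the $f'$-orbits of the rotational sets.
It meets every ball, so it is $\eta$-dense.
It remains to show that $X$ is a skeleton.

In each annulus of $\mathcal A$, take two essential curves, one close to each end.
Their isotopy classes relative to $X$ are permuted by $f'$.
They cut $S$ into inner pieces, one in each annulus, and outer pieces, one for each component $Z$ of $S\setminus\bigcup\mathcal A$.
The return class on an inner piece has finite order, since the points of $X$ in it form a rotational set.
The outer piece is trivial if $Z$ is a point.

Suppose that $Z$ is not a point, so that $f'=f$ near $Z$ and near each of its iterates.
Each component of $S\setminus Z$ is an open disc containing one of the annuli adjacent to $Z$.
It is periodic under $f$, so it contains a periodic point.
Choose one in each disc, and let $X_Z$ consist of these points together with $X\cap Z$.
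Let $f^n$ be an iterate which preserves $Z$ and fixes $X_Z$ pointwise.
If the curves are close enough to $Z$, then the outer piece, punctured at $X\cap Z$, is a deformation retract of $S\setminus X_Z$.
Every loop in it can be homotoped into an arbitrarily small neighbourhood of $Z$, where $f'^{\,n}=f^n$.
So the class of $f'^{\,n}$ on the outer piece is the class of $f^n$ relative to $X_Z$.
This has no pseudo-Anosov component, because $\htop(f)=0$.
\end{proof}

\subsection{Approximation by models of zero entropy}

\begin{proof}[Proof of the main theorem]
Theorem~\ref{thm:skeleton} and Corollary~\ref{cor:model} show that (1) implies (2).

To see that (2) implies (3), let $g$ be integrable, preserving the Morse--Bott function $H$.
Let $g_1$ be the composition of $g$ with the gradient flow of $H$ for a short time.
Then $H$ increases strictly along orbits of $g_1$ outside its critical set.
So the chain recurrent set of $g_1$ is the critical set, which is a finite union of points and circles.
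The map $g$ preserves the Hessian of $H$ and an area form, and the gradient flow strictly increases the Hessian form in non-degenerate directions.
It follows that the isolated critical points are hyperbolic periodic points of $g_1$, and that the critical circles are normally hyperbolic.
A small perturbation makes the return maps of these circles Morse--Smale.
The chain recurrent set is then finite and hyperbolic, and a further Kupka--Smale perturbation gives a Morse--Smale diffeomorphism.

Finally, suppose that $\htop(f)>0$.
By Katok's theorem \cite{Kat80}, an iterate of $f$ has a horseshoe.
The crossings of its rectangles persist under uniformly small perturbations, so every homeomorphism near $f$ has positive entropy.
Morse--Smale diffeomorphisms have zero entropy, so (3) implies (1).
\end{proof}

\begin{remark}
If $f$ has exactly two periodic points, then the skeleton of Theorem~\ref{thm:skeleton} consists of these points and a rotational set.
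Its mapping class has finite order, and we may take $g=\iota$ in Theorem~\ref{thm:model}.
The approximants are then periodic, which is the conclusion of Bramham's theorem in the setting of the sphere.
\end{remark}

\end{document}
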